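\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\divi}{div}

\title{Strong Linkage of Pfister Forms and Symbols\\ over Arithmetic Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a function field in $d\geq 1$ variables over a finite field, or in $d-1$ variables over a local field, and let $n$ be a positive integer, prime to $p$ if the local field is $p$-adic. We prove that any finitely many classes in $H^{d+1}(F,\Z/n(d))$ are symbols with $d$ slots in common. In particular every class is a single symbol, and, outside the dyadic case, any finitely many $(d+1)$-fold Pfister forms over $F$ have a common $d$-fold factor. We also prove that any finitely many $3$-fold Pfister forms over the function field of a curve over a totally imaginary number field or a dyadic field have a common $2$-fold factor.
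\end{abstract}

\section{Introduction}

Quadratic $r$-fold Pfister forms over a field $F$ are called linked when a single $(r-1)$-fold Pfister form, quadratic or bilinear, divides all of them. For $r=2$ this means that the corresponding quaternion algebras have a maximal subfield in common. When every finite set of $r$-fold Pfister forms is linked, one speaks of strong linkage. Similarly, the Milnor $K$-group $K_r^M(F)/n$ is strongly linked if each of its finite subsets consists of multiples of one symbol of length $r-1$ (see \cite{BG}).

Linkage of triples is a property of the top degree. It was shown in \cite[Theorem 5.1]{Becher} for nonreal fields of characteristic different from $2$, and in \cite{CDL} for fields of characteristic $2$, that if all triples of $r$-fold Pfister forms are linked then $I_q^{r+1}F=0$. In the other direction, when $\chr F\neq 2$, all triples are linked as soon as $u(F(t))\leq 2^{r+1}$ \cite[Corollary 5.4]{Becher}. This applies to function fields over finite fields and, by \cite{Leep}, over $p$-adic fields. It was asked in \cite[Question 5.2]{Becher} whether linkage of triples implies strong linkage. The answer is negative: four quaternion algebras over $\mathbb{C}(x,y)$ without a common maximal subfield were found in \cite{CT}. Hence such bounds on the $u$-invariant cannot take us beyond three forms.

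Strong linkage does hold for $K_2$ of a global field \cite{Lenstra}. It was proven in \cite{BG} for $K_2/n$ of certain two-dimensional fields over a henselian base with algebraically closed residue field. In degree three the known results concern the weaker statement that every class is a symbol. For prime $n$, and in the presence of the $n$-th roots of unity, this was proven in \cite{PS10} for $p$-adic curves with $n\neq p$, in \cite{PS16} for surfaces over finite fields, and in \cite{Suresh} for curves over totally imaginary number fields and over all $p$-adic fields. The first of these results was extended to composite $n$ in \cite{Gosavi}. Pairs of Pfister forms over curves over higher local fields were treated in \cite{Daans}.

In this paper we prove strong linkage in the top degree for function fields of arbitrary dimension over finite and local fields. Let $F$ be finitely generated of transcendence degree $d\geq1$ over a finite field, or of transcendence degree $d-1$ over a local field. Let $n\geq 1$, with $p\nmid n$ if the local field is $p$-adic. We show in Theorem \ref{main} that any classes $\alpha_1,\dots,\alpha_m\in H^{d+1}(F,\Z/n(d))$ can be written as
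$$\alpha_i=\chi_i\cup\{a_1,\dots,a_d\},\qquad \chi_i\in H^1(F,\Z/n),$$
with the same $a_1,\dots,a_d\in F^\times$, and that $K^M_{d+1}(F)/n$ is strongly linked. No roots of unity are required. The case $d=1$, $m=1$ is the cyclicity theorem for central simple algebras over local fields and global function fields. To our knowledge, for $d\geq3$ even the case $m=1$ is new when $n$ is an odd prime different from $\chr F$. We conclude that the $(d+1)$-fold Pfister forms over $\mathbb{F}_q(x_1,\dots,x_d)$, for example, are strongly linked, whereas the $d$-fold forms over $\mathbb{C}(x_1,\dots,x_d)$ are not when $d\geq2$ \cite{CT}. In the last section we strengthen the theorem of \cite{Suresh} to strong linkage.

As in \cite{PS10,PS16,Suresh}, we build a symbol with the right local behavior and finish with a Hasse principle, here those of Kerz and Saito \cite{KS} and of Kato \cite{Kato}. The main point is that resolution of singularities is not needed. A variant of the tropical compactifications of \cite{Tevelev} confines the problem to a curve, where class field theory solves it.

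\section{Symbols and the Hasse Principle}

For general reference on quadratic forms see \cite{EKM}. If $n$ is invertible in $F$, we put $\Z/n(r)=\mu_n^{\otimes r}$ and write $(a)\in H^1(F,\mu_n)$ for the Kummer class of $a\in F^\times$. By the norm residue theorem of Rost and Voevodsky \cite{Voe}, the cup product gives an isomorphism $K_r^M(F)/n\cong H^r(F,\mu_n^{\otimes r})$. In characteristic $p$, the $p$-primary part of $H^{r+1}(F,\Z/n(r))$ is defined by logarithmic de Rham--Witt forms, as in \cite{Kato}. In every case, $\chi\in H^1(F,\Z/n)$ and $a_1,\dots,a_r\in F^\times$ define a symbol $\chi\cup\{a_1,\dots,a_r\}\in H^{r+1}(F,\Z/n(r))$.

A local field is always nonarchimedean with finite residue field, and a $p$-adic field is a finite extension of $\mathbb{Q}_p$. We denote by $O$ a finite field or the ring of integers of a local field or of a totally imaginary number field, and by $k$ its field of fractions. A \emph{model} of $F$ is an integral projective $O$-scheme $X$ with function field $F$. It need not be normal. For $x\in X$ we write $\cO_x$, $\fm_x$ and $\kappa(x)$ for the local ring, its maximal ideal and its residue field. If $x$ is closed then $\kappa(x)$ is finite, and we put $F_x=F\otimes_{\cO_x}\cO_x^h$, where $\cO_x^h$ is the henselization.

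\begin{lem}\label{units}
Let $x\in X$ be a closed point, let $n$ be invertible in $O$, and let $u,u'\in\cO_x^\times$. Then $(u)\cup(u')$ vanishes over $F_x$. If $u(x)$ is an $n$-th power in $\kappa(x)$, then $(u)$ vanishes over $F_x$.
\end{lem}

\begin{proof}
These classes come from the \'etale cohomology of $\cO_x^h$, which equals that of the finite field $\kappa(x)$.
\end{proof}

We make use of the following two results. In both of them, $O$ is a finite field or the ring of integers of a local field.

\begin{thm}[{Kerz--Saito \cite[Theorem 0.4]{KS}}]\label{KS}
Let $X$ be a regular model of $F$, flat over $O$ and of dimension $d\geq1$, and let $n$ be invertible in $O$. A class in $H^{d+1}(F,\mu_n^{\otimes d})$ is zero if its residues along all prime divisors of $X$ are zero.
\end{thm}

\begin{thm}[{Gabber \cite[Theorems 2.1 and 2.4]{IT}}]\label{Gabber}
Let $X$ be a model which is flat over $O$, and let $\ell$ be a prime invertible in $O$. There are a regular integral scheme $\widetilde X$ and a projective, surjective, generically finite morphism $\widetilde X\to X$ of degree prime to $\ell$.
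\end{thm}

We need the following consequence for singular models.

\begin{prop}\label{hasse}
Let $O$ be a finite field or the ring of integers of a local field, let $n$ be invertible in $O$, and let $X$ be a model of $F$ of dimension $d$. If $\alpha\in H^{d+1}(F,\mu_n^{\otimes d})$ vanishes over $F_x$ for every closed point $x\in X$, then $\alpha=0$.
\end{prop}

\begin{proof}
We use induction on $d$. If $d=0$ then $F_x=F$. Let $d\geq1$. We may assume that $n$ is a power of a prime $\ell$ and, after replacing $O$ by its residue field if necessary, that $X$ is flat over $O$. The hypothesis passes to the scheme $\widetilde X$ of Theorem \ref{Gabber}, and restriction to its function field is injective on $\ell$-primary cohomology. So we may assume that $X$ is regular.

Let $Z\subset X$ be a prime divisor. Residues commute with \'etale localization, so the residue of $\alpha$ along $Z$ satisfies the hypothesis on the $(d-1)$-dimensional model $Z$. It is zero by induction, and Theorem \ref{KS} gives $\alpha=0$.
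\end{proof}

\section{Models and Rational Functions}

In this section we construct a model on which a given finite set of functions becomes monomial in just $d$ divisors. We then construct rational functions with prescribed behavior along a curve.

For the first two lemmas, $O$ is a finite field or the ring of integers of a local field, and $F/k$ is finitely generated of transcendence degree $e$. We put $d=e$ in the finite case and $d=e+1$ in the local case, so that $d$ is the dimension of any model of $F$. The next lemma adapts the tropical compactifications of \cite{Tevelev}; compare also \cite{Hacking} for the dimension of the strata.

\begin{lem}\label{model}
Let $O'/O$ be a finite unramified extension such that $F'=F\otimes_OO'$ is a field, and let $U\subset F'^\times$ be a finitely generated subgroup. There are a model $X$ of $F$ and effective Cartier divisors $D_1,\dots,D_d$ on $X$ with the following properties.
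\begin{enumerate}
\item[$(1)$] $\dim\bigcap_{j\in I}D_j\leq d-|I|$ for every $I\subseteq\{1,\dots,d\}$.
\item[$(2)$] At every point of $X'=X\times_OO'$, every element of $U$ is a unit times a product of integral powers of local equations of the $D_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G=\Gal(O'/O)$ and let $k'$ be the field of fractions of $O'$. Choose a $G$-stable set $\{z_1,\dots,z_m\}\subset F'^\times$ which generates $F'$ over $k'$ and generates a group containing $U$. In the local case let also $z_0$ be a uniformizer of $O$. Let $M$ be the free abelian group on the indices, with its permutation action of $G$, and write $z^\mu\in F'^\times$ for the monomial with exponent $\mu\in M$.

For each set $J\subseteq\{1,\dots,m\}$ with $|J|=e+1$, fix a nontrivial polynomial relation over $k'$ among the $z_i$ with $i\in J$. In the local case, write each coefficient as a unit times a power of $z_0$. The relation then reads
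\begin{equation}\label{relation}
\sum_\mu c_\mu z^\mu=0,\qquad c_\mu\in O'^\times,
\end{equation}
where the exponents $\mu$ are supported on $J\cup\{0\}$ and have distinct restrictions to $J$. Let $R\subset M\setminus\{0\}$ be a finite $G$-stable set containing the basis of $M$ and all differences of two distinct exponents in any one of these relations.

The hyperplanes $\mu^\perp$, for $\mu\in R$, define a complete, projective, $G$-invariant fan in $\operatorname{Hom}(M,\mathbb{R})$. Every such fan has a smooth, projective, $G$-invariant subdivision $\Delta$ \cite{CTHS}. Let $\Delta'$ be the barycentric subdivision of $\Delta$, which has the same three properties. Its rays $\rho(\tau)$ correspond to the nonzero cones $\tau\in\Delta$, and its cones correspond to chains $\tau_1\subsetneq\dots\subsetneq\tau_s$. Let $Y$ be the toric $O'$-scheme of $\Delta'$. The $z_i$ define an $F'$-point of the torus of $Y$. Its closure $X'$ is an integral projective $O'$-scheme with function field $F'$.

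Let $y\in X'$ lie in the orbit of the cone $\tau'\in\Delta'$ given by $\tau_1\subsetneq\dots\subsetneq\tau_s$. The interior of $\tau'$ lies in the interior of $\tau_s$, and every $\mu\in R$ has constant sign on $\tau_s$. Hence
\begin{equation}\label{sign}
\text{for $\mu\in R$:}\quad z^{\mu}\in\cO_y\text{ or }z^{-\mu}\in\cO_y,\quad\text{and}\quad z^\mu\in\cO_y^\times\iff\mu\in\tau_s^\perp .
\end{equation}
Choose a valuation ring of $F'$ dominating $\cO_y$. In each relation \eqref{relation} two terms have the same value. By \eqref{sign}, the difference of their exponents lies in $\tau_s^\perp$. Thus any $e+1$ of the basis vectors with indices in $\{1,\dots,m\}$ are linearly dependent modulo $\tau_s^\perp$ and, in the local case, the basis vector with index $0$. Therefore
$$\dim\tau_s=\operatorname{rank}\bigl(M/(M\cap\tau_s^\perp)\bigr)\leq d.$$

For $1\leq j\leq d$, let $D_j'$ be the restriction to $X'$ of the sum of the toric divisors of the rays $\rho(\tau)$ with $\dim\tau=j$. The toric divisors through $y$ are those of $\rho(\tau_1),\dots,\rho(\tau_s)$, and the numbers $\dim\tau_i$ are distinct and at most $d$. So exactly $s$ of the $D_j'$ pass through $y$, and near $y$ each of them is the restriction of one toric divisor. Since $Y$ is smooth, this gives (2) for the $D_j'$.

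For (1), it is enough to show that $\dim V\leq d-\dim\tau'$ whenever $V\subseteq X'$ is irreducible and closed with generic point in the orbit of $\tau'$. We use induction on $\dim V$. The case $\dim V=0$ holds because $\dim\tau'=s\leq d$. Let $\dim V>0$, and suppose that $V$ is contained in the orbit. Then $V$ is affine and proper over $O'$, hence finite. So we are in the local case, and $z_0$ is a unit at the generic point of $V$. By \eqref{sign} it is a unit at every point of $V$, which is impossible because $V$ meets the special fiber. Hence $V$ meets a toric divisor which does not contain it. A component of the intersection has dimension $\dim V-1$, and its generic point lies in the orbit of a cone strictly containing $\tau'$. The induction hypothesis applies to it.

Finally, $G$ acts on $X'$ compatibly with its action on $O'$, and it preserves each $D_j'$. By Galois descent, $X'$ and the $D_j'$ come from a model $X$ of $F$ and divisors $D_j$ on $X$.
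\end{proof}

\begin{lem}\label{slots}
Let $X$ and $D_1,\dots,D_d$ be as in Lemma \ref{model}, and let $S$ be the finite set $D_1\cap\dots\cap D_d$. There are $a_1,\dots,a_d\in F^\times$ and effective Cartier divisors $C_j\supseteq D_j$ such that
\begin{enumerate}
\item[$(1)$] $a_j$ is a unit outside $C_j$;
\item[$(2)$] near $S$ we have $C_j=D_j$, and $a_j$ is a local equation of $D_j$;
\item[$(3)$] $\dim\bigcap_{j\in I}C_j\leq d-|I|$ for every $I\subseteq\{1,\dots,d\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $C_j=D_j$, and enlarge these divisors one at a time. At the $j$-th step, let $Q$ consist of $S$ and the generic points of all the intersections $\bigcap_{i\in I}C_i$ with $j\notin I$, including $X$ itself. For large $N$, the line bundles $\cO(N)(-D_j)$ and $\cO(N)$ have sections which vanish at no point of the finite set $Q$. Let $E_j$ and $E_j'$ be their divisors. Take $a_j$ with $\divi(a_j)=D_j+E_j-E_j'$, and put $C_j=D_j+E_j+E_j'$. The choice of $Q$ gives (2) and preserves (3).
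\end{proof}

Now let $O$ be any of the rings of Section 2, let $X$ be a model of $F$, and let $B\subseteq X$ be a reduced closed subscheme of pure dimension one. Let $\Gamma$ be an irreducible component of $B$, with function field $K_\Gamma$. We call $\Gamma$ \emph{global} if $K_\Gamma$ is a global field. Otherwise $K_\Gamma$ is a local field and $\Gamma$ has a single closed point. Each finite place $w$ of $K_\Gamma$ has a center $y(w)\in\Gamma$. We write $(u,L/K_\Gamma)_w$ for the local Artin symbol.

\begin{lem}\label{function}
Let $T$ be a finite set of closed points of $B$, containing the nonregular points of $B$ and the closed points of the nonglobal components. For each global component $\Gamma$, let $L_\Gamma/K_\Gamma$ be a cyclic extension which is unramified at the places centered outside $T$. For each $y\in T$, let $u_y\in\cO_y$ be nonzero on every component through $y$. Assume that for each global $\Gamma$,
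\begin{equation}\label{reciprocity}
\prod_{y(w)\in T}(u_{y(w)},L_\Gamma/K_\Gamma)_w=1 .
\end{equation}
Then for every $N\geq1$ there is $f\in F^\times$, a unit at the generic points of $B$, such that
\begin{enumerate}
\item[$(1)$] $f-u_y\in\fm_y^N$ for all $y\in T$;
\item[$(2)$] for every closed point $y\in B\setminus T$, either $f\in\cO_y^\times$, or $y$ splits completely in $L_\Gamma$, where $\Gamma$ is the component through $y$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $B\neq\emptyset$. We first construct a function $f_\Gamma\in K_\Gamma^\times$ on each component. If $\Gamma$ is nonglobal with closed point $y$, let $f_\Gamma$ be the restriction of $u_y$.

Let $\Gamma$ be global. Choose a large modulus $\mathfrak{f}$ whose support is the set of places over $T$ and which is divisible by the conductor of $L_\Gamma$. By weak approximation there is $f_0\in K_\Gamma^\times$ with $f_0/u_{y(w)}\equiv1\bmod\mathfrak{f}$ at each of these places $w$. Let $\mathfrak{a}$ be the part of $\divi(f_0)$ prime to $\mathfrak{f}$. There are no real places, so by \eqref{reciprocity} and Artin reciprocity, $\mathfrak{a}$ lies in the kernel of the Artin map from the ray class group modulo $\mathfrak{f}$ to $\Gal(L_\Gamma/K_\Gamma)$.

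This kernel is generated by the places outside $\mathfrak{f}$ which split completely in $L_\Gamma$. Indeed, these places generate a subgroup of finite index. Its class field contains $L_\Gamma$ and splits all of them, so it equals $L_\Gamma$ by Chebotarev's theorem. Hence there is $g\equiv1\bmod\mathfrak{f}$ such that all zeros and poles of $f_\Gamma=f_0/g$ outside $\mathfrak{f}$ split completely in $L_\Gamma$.

Let $P\subset B\setminus T$ be a finite set of completely split points which contains these zeros and poles and meets every global component. The normalization of $B$ is finite over $B$. So if the moduli are large enough, the $f_\Gamma$ glue to a regular function $\bar f$ on $B\setminus P$ with $\bar f-u_y\in\fm_y^N\cO_{B,y}$ for all $y\in T$. This function is a unit outside $P\cup T$.

We claim that there is an affine open $W\subseteq X$ with $W\cap B=B\setminus P$. Call a component vertical if it is a curve over a finite field. A line bundle on $B$ which has degree zero on all vertical components is torsion. This is true on the normalization, by the finiteness of class numbers, and pullback to the normalization has finite kernel because the closed points have finite residue fields. Choose an effective divisor $A$ on $B$ with support $P$, and $b\geq1$, such that $A$ and $\cO(b)$ have the same degree on each vertical component. Then some positive power of $\cO(1)|_B$ has a section with zero set exactly $P$. A power of this section lifts to $X$, and we take for $W$ the locus where the lift does not vanish.

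Now lift $\bar f$ to $f\in\cO(W)$. By the Chinese remainder theorem, we can add to $f$ an element of the ideal of $B\cap W$ so that (1) holds. Then (2) holds by the choice of $P$.
\end{proof}

\section{Strong Linkage over Finite and Local Fields}

In this section $F$ is a finitely generated field of transcendence degree $d\geq1$ over a finite field $k$, or of transcendence degree $d-1\geq 0$ over a local field $k$. We begin with the case where $n$ is invertible in $O$.

\begin{prop}\label{tame}
Let $n$ be invertible in $O$ and let $r\in\Z$. For every finite subset of $H^{d+1}(F,\mu_n^{\otimes r})$ there are $a_1,\dots,a_d\in F^\times$ such that this subset is contained in
$$H^1(F,\mu_n^{\otimes(r-d)})\cup(a_1)\cup\dots\cup(a_d).$$
\end{prop}

\begin{proof}
We may assume that $k$ is algebraically closed in $F$. Let $O'/O$ be a finite unramified extension containing the $n$-th roots of $1$ and of $-1$. Then $F'=F\otimes_OO'$ is a field. Since $\operatorname{cd}_\ell F\leq d+1$ for every prime $\ell\mid n$, corestriction from $F'$ to $F$ is surjective in degree $d+1$ \cite{Serre}. Choose preimages of the given classes. By the projection formula, it is enough to find $a_1,\dots,a_d\in F^\times$ such that each of these preimages is a multiple of
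$$\sigma=(a_1)\cup\dots\cup(a_d).$$

Over $F'$ we identify all twists of $\mu_n$, and we have $(z)\cup(z)=(z)\cup(-1)=0$. So the norm residue theorem gives a surjection $\bigwedge^{d+1}F'^\times\to H^{d+1}(F',\Z/n)$. Choose a finitely generated subgroup $U\subset F'^\times$ such that all our preimages come from $\bigwedge^{d+1}U$. Let $X$, $D_j$, $C_j$ and $a_j\in F^\times$ be given by Lemmas \ref{model} and \ref{slots}. From now on we work over $O'$, and we write $F,X,D_j,C_j$ for the objects obtained by base change. Fix a class $\alpha$ which is the image of some $\xi\in\bigwedge^{d+1}U$. We shall find $f\in F^\times$ with $\alpha=(f)\cup\sigma$.

\medskip
\noindent\emph{Step 1: the local form of $\alpha$.}
For any point $y\in X$, put $I(y)=\{j: y\in D_j\}$ and choose local equations $t_j$ of $D_j$ for $j\in I(y)$. No two of the $D_j$ have a common component, so the $t_j$ are multiplicatively independent modulo $\cO_y^\times$. By Lemma \ref{model} (2), $U$ is contained in the direct product $\cO_y^\times\times\prod_{j\in I(y)}t_j^{\Z}$. In the exterior algebra of this product we can therefore write, in a unique way,
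\begin{equation}\label{expansion}
\xi=\sum_{J\subseteq I(y)}\xi_{y,J}\wedge t_J,\qquad \xi_{y,J}\in{\textstyle\bigwedge^{d+1-|J|}}\,\cO_y^\times,
\end{equation}
where $t_J$ is the wedge product of the $t_j$, $j\in J$, in increasing order. Multiplying the $t_j$ by units does not change the leading coefficient $\xi_y=\xi_{y,I(y)}$. (This coefficient is a form of Parshin's higher tame symbol.)

Let $S=D_1\cap\dots\cap D_d$. For $x\in S$ we take $t_j=a_j$, and we put $u_x=\xi_x\in\cO_x^\times$. By Lemma \ref{units}, the terms of \eqref{expansion} with $|J|\leq d-1$ contribute nothing over $F_y$ when $y$ is closed. Hence for closed points $y$,
\begin{equation}\label{localform}
\alpha=(u_y)\cup\sigma\ \text{ over $F_y$ if $y\in S$},\qquad \alpha=0\ \text{ over $F_y$ if $y\notin S$}.
\end{equation}

\medskip
\noindent\emph{Step 2: a curve.}
Let $B=\bigcup_{i=1}^d\bigcap_{j\neq i}C_j$, with its reduced structure. By Lemma \ref{slots} (3) and Krull's theorem, $B$ is empty or of pure dimension one. Let $T$ consist of the points of $C_1\cap\dots\cap C_d$, the nonregular points of $B$, and the closed points of the nonglobal components. Then $T$ is finite and $S\subseteq T$. Put $u_y=1$ for $y\in T\setminus S$.

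For each component $\Gamma$ of $B$ there is exactly one index $i$ with $\Gamma\not\subseteq C_i$. The function $a_i$ is a unit at every point of $\Gamma\setminus T$. If $\Gamma$ is global, put $L_\Gamma=K_\Gamma(\sqrt[n]{a_i})$. This extension is cyclic, and it is unramified outside $T$.

We check \eqref{reciprocity}. In terms of the $n$-th Hilbert symbols of $K_\Gamma$, it states that
\begin{equation}\label{hilbert}
\prod_{y(w)\in S}(u_{y(w)},a_i)_w=1 .
\end{equation}
This is clear if $\Gamma$ does not meet $S$. Otherwise, by Lemma \ref{slots} (2), $\Gamma$ lies in $D_j$ for all $j\neq i$. Its generic point $\gamma$ then has $I(\gamma)=\{j:j\neq i\}$, and so $\xi_\gamma\in\bigwedge^2\cO_\gamma^\times$. Restricting $\xi_\gamma$ to $\Gamma$ and applying the Hilbert symbols, we obtain roots of unity $h_w$ with $\prod_wh_w=1$.

We compute $h_w$ from the expansion \eqref{expansion} at $y=y(w)$. If $y\notin S$, then $I(y)=I(\gamma)$ and $\xi_\gamma$ is the image of $\xi_y\in\bigwedge^2\cO_y^\times$. The Hilbert symbol of two units is trivial since $n$ is invertible, so $h_w=1$. If $y\in S$, only the terms with $J=\{1,\dots,d\}$ and $J=I(\gamma)$ contribute to $\xi_\gamma$, and
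$$\xi_\gamma=(-1)^{i-1}\,u_y\wedge a_i+\xi_{y,I(\gamma)},\qquad \xi_{y,I(\gamma)}\in{\textstyle\bigwedge^2}\,\cO_y^\times .$$
So $h_w=(u_y,a_i)_w^{\pm1}$, with a sign depending only on $i$. This proves \eqref{hilbert}.

\medskip
\noindent\emph{Step 3: the last slot.}
Let $f$ be given by Lemma \ref{function} with $N=1$. We claim that $\alpha=(f)\cup\sigma$ over $F_y$ for every closed point $y\in X$. We use Lemma \ref{units} and \eqref{localform} in each case.
\begin{itemize}
\item If $y\in T$, then $f/u_y\equiv1\bmod\fm_y$, so $(f)=(u_y)$ over $F_y$. The claim follows, since $u_y=1$ when $y\notin S$.
\item If $y\in B\setminus T$, let $\Gamma$ be the component through $y$ and $i$ its index, so that $a_i\in\cO_y^\times$. Either $f$ is also a unit at $y$, or $y$ splits completely in $L_\Gamma$, in which case $a_i(y)$ is an $n$-th power. In both cases $(f)\cup\sigma=0=\alpha$ over $F_y$.
\item If $y\notin B$, then at least two of the $a_j$ are units at $y$, so $\sigma=0$ and $\alpha=0$ over $F_y$.
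\end{itemize}
By Proposition \ref{hasse}, $\alpha=(f)\cup\sigma$.
\end{proof}

\begin{thm}\label{main}
Let $F$ be finitely generated of transcendence degree $d\geq1$ over a finite field, or of transcendence degree $d-1\geq0$ over a local field $k$. Let $n\geq1$, and if $k$ is $p$-adic assume that $p\nmid n$.
\begin{enumerate}
\item[$(1)$] For any $\alpha_1,\dots,\alpha_m\in H^{d+1}(F,\Z/n(d))$ there are $a_1,\dots,a_d\in F^\times$ and $\chi_1,\dots,\chi_m\in H^1(F,\Z/n)$ such that $\alpha_i=\chi_i\cup\{a_1,\dots,a_d\}$ for all $i$.
\item[$(2)$] For any $\beta_1,\dots,\beta_m\in K^M_{d+1}(F)/n$ there are $a_1,\dots,a_d,f_1,\dots,f_m\in F^\times$ such that $\beta_i=\{f_i,a_1,\dots,a_d\}$ for all $i$.
\end{enumerate}
\end{thm}

\begin{proof}
If $n$ is invertible in $O$, these are the cases $r=d$ and $r=d+1$ of Proposition \ref{tame}. Otherwise $\chr F=p$ and $n=n_0p^s$ with $p\nmid n_0$. The $p$-primary part is elementary, as we now recall. We have $[F:F^p]=p^d$, so $\Omega^1_F$ has dimension $d$ over $F$. The group $K^M_{d+1}(F)/p$ embeds in $\Omega_F^{d+1}=0$ \cite[Theorem 2.1]{BK}. So (2) follows from the case of $n_0$.

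For (1), choose $a_1,\dots,a_d$ which work for the prime-to-$p$ parts of the $\alpha_i$. Replacing $a_j$ by $a_jc^{n_0}$ does not affect this property, and it adds $n_0\dlog c$ to $\dlog a_j$. Since the forms $\dlog c$ span $\Omega^1_F$, we can arrange successively that $\dlog a_1,\dots,\dlog a_d$ is a basis of $\Omega_F^1$. It remains to show that the map
$$H^1(F,\Z/p^s)\to H^{d+1}(F,\Z/p^s(d)),\qquad\chi\mapsto\chi\cup\{a_1,\dots,a_d\},$$
is surjective. For $s=1$ the target is a quotient of $\Omega^d_F=F\cdot\dlog a_1\wedge\dots\wedge\dlog a_d$. The class of $g\dlog a_1\wedge\dots\wedge\dlog a_d$ is the image of the Artin--Schreier character of $g$. The general case follows by induction on $s$, from the exact sequence
$$H^{d+1}(F,\Z/p^{s-1}(d))\to H^{d+1}(F,\Z/p^{s}(d))\to H^{d+1}(F,\Z/p(d))$$
and the surjectivity of $H^1(F,\Z/p^s)\to H^1(F,\Z/p)$.
\end{proof}

\begin{cor}
Under the hypotheses of Theorem \ref{main}, every element of $H^{d+1}(F,\Z/n(d))$ or of $K^M_{d+1}(F)/n$ is a symbol. Any finitely many elements of one of these groups are split by a single extension $F(\sqrt[n]{a})$.
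\end{cor}

\begin{proof}
Take $m=1$ for the first statement, and $a=a_1$ for the second.
\end{proof}

\begin{cor}\label{pfister}
Let $F$ be as in Theorem \ref{main}, where $k$ is not a finite extension of $\mathbb{Q}_2$. For any quadratic $(d+1)$-fold Pfister forms $\varphi_1,\dots,\varphi_m$ over $F$, there are a bilinear $d$-fold Pfister form $\pi$ and quadratic $1$-fold Pfister forms $\psi_1,\dots,\psi_m$ such that $\varphi_i\cong\pi\otimes\psi_i$ for all $i$.
\end{cor}

\begin{proof}
A quadratic $(d+1)$-fold Pfister form is determined up to isometry by its symbol in $H^{d+1}(F,\Z/2(d))$; see \cite[Sections 6, 16 and 23]{EKM}. Apply Theorem \ref{main} with $n=2$, and take $\pi=\langle\!\langle a_1,\dots,a_d\rangle\!\rangle$.
\end{proof}

\section{Curves over Number Fields}

Let now $k$ be a totally imaginary number field or a $p$-adic field, and let $F$ be the function field of a curve over $k$. Let $\ell$ be a prime such that $k$ contains a primitive $\ell$-th root of unity $\zeta$. In this section we prove strong linkage in $H^3(F,\Z/\ell(2))$. The prime $\ell$ need not be invertible in $O$, so a different argument is required, although Lemma \ref{function} is again the main tool.

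By \cite{Lipman}, $F$ has a regular model $X$. For each prime divisor $Z\subset X$, the field $K_Z$ is global or local, and Kato defines a residue map $\partial_Z\colon H^3(F,\Z/\ell(2))\to\Br(K_Z)$. We use the following facts from \cite[Section 1, Theorem 0.8 and Proposition 5.2]{Kato}.
\begin{enumerate}
\item[(K1)] The map $\partial_Z$ factors through the completion of $F$ at $Z$. A given class has zero residue along almost all $Z$. If $\chi\in H^1(F,\Z/\ell)$ is unramified along $Z$, then $\partial_Z(\chi\cup\{a,f\})$ equals $\ord_Z(a)\,\chi|_Z\cup(f|_Z)$ when $\ord_Zf=0$, and $-\ord_Z(f)\,\chi|_Z\cup(a|_Z)$ when $\ord_Za=0$.
\item[(K2)] For every class $\alpha$ and every closed point $x\in X$, the sum of the local invariants $\inv_w\partial_Z\alpha$, over all $Z\ni x$ and all places $w$ of $K_Z$ centered at $x$, is zero.
\item[(K3)] If $\partial_Z\alpha=0$ for all $Z$, then $\alpha=0$.
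\end{enumerate}
We regard the local invariants as elements of $\Z/\ell$. If $\psi$ is a character unramified at $w$, then $\inv_w(\psi\cup(b))=w(b)\,\psi(\Frob_w)$.

\begin{lem}\label{brauer}
Let $D_1,D_2$ be regular divisors on $X$ which meet transversally in a nonempty set $S$, and suppose that every component of $D=D_1+D_2$ meets $S$. There are $\chi\in H^1(F,\Z/\ell)$, $a\in F^\times$ and a divisor $H$ disjoint from $S$ with the following properties, where $B$ denotes the support of $\divi(a)$.
\begin{enumerate}
\item[$(1)$] $\chi$ is unramified outside $H$, and $\chi(\Frob_x)\neq0$ for all $x\in S$.
\item[$(2)$] $\divi(a)=D_1-D_2$ near $S$, and $B$ has no component in common with $H$.
\item[$(3)$] $\chi\cup(a)$ vanishes over the completion of $F$ at each component of $H$.
\item[$(4)$] If $Z\not\subseteq H$ is a prime divisor and $w$ is a place of $K_Z$ centered on $H\setminus B$, then $\inv_w(\chi|_Z\cup(a|_Z))=0$.
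\end{enumerate}
\end{lem}

\begin{proof}
Put $\lambda=\zeta-1$. The polynomial $\Phi(t)=\lambda^{-\ell}((1+\lambda t)^\ell-1)$ is monic over $O$, and it is congruent to $t^\ell-t$ modulo $\lambda$. By Artin--Schreier theory if $\chr\kappa(x)=\ell$, and by Kummer theory otherwise, there is $g\in F$, regular at $S$, such that $\Phi(t)-g(x)$ is irreducible over $\kappa(x)$ for each $x\in S$. Let $\chi$ be a character defining the cyclic extension $L=F(\sqrt[\ell]{1+\lambda^\ell g})$, and let $Y$ be the normalization of $X$ in $L$. The branch locus $H$ of $Y\to X$ is a divisor by purity, and it avoids $S$. This gives (1). No component of $D$ lies in $H$, because each of them meets $S$.

The image of the trace $\cO_Y\to\cO_X$ contains $\cO_X(-rH)$ for some $r\geq1$. Let $y\in H$, let $h$ be a local equation of $H$ at $y$, and let $\theta\in L$ be integral over $\cO_y$ with trace $h^r$. Then
$$N_{L/F}(1+h^{r+1}\theta t)=1+h^{2r+1}\bigl(t+hQ(t)\bigr),\qquad Q\in\cO_y[t].$$
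By Hensel's lemma we obtain the following. If $V$ is a complete discrete valuation ring and $\cO_y\to V$ is a local homomorphism under which $h$ is nonzero, then the image of each element of $1+h^{2r+1}\cO_y$ is a norm from the pullback of $Y$ to the field of fractions of $V$.

The semilocal ring of $X$ at $S$ and the generic points of $H$ is regular, so $D_1$ and $D_2$ have equations $t_1$ and $t_2$ in it. By the Chinese remainder theorem, it contains a unit $\varepsilon$ such that $a=\varepsilon t_1/t_2$ lies in $1+h^{2r+1}\cO_y$ at each generic point $y$ of $H$. This gives (2). Since $X$ is normal, $a\in1+h^{2r+1}\cO_y$ holds for all $y\in H\setminus B$. Now (3) and (4) follow from the previous paragraph.
\end{proof}

\begin{thm}\label{curves}
Let $F$ be the function field of a curve over a totally imaginary number field or a $p$-adic field which contains a primitive $\ell$-th root of unity. For any $\alpha_1,\dots,\alpha_m\in H^3(F,\Z/\ell(2))$ there are $\chi\in H^1(F,\Z/\ell)$ and $a,f_1,\dots,f_m\in F^\times$ such that $\alpha_i=\chi\cup\{a,f_i\}$ for all $i$.
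\end{thm}

\begin{proof}
Let $D$ be the union of the prime divisors along which some $\alpha_i$ has a nonzero residue. Blow up closed points until the total transform of $D$ has strict normal crossings, and then blow up all the crossings once more. The strict transform and the last exceptional divisor are both regular. So on the new model we have $D=D_1+D_2$, with $D_1$ and $D_2$ regular and transversal. Let $S=D_1\cap D_2$. By (K2), the residues of the $\alpha_i$ have trivial local invariants outside $S$. Hence every component of $D$ meets $S$. If $S=\emptyset$, then all the $\alpha_i$ are zero by (K3). Otherwise take $\chi,a,H,B$ as in Lemma \ref{brauer}, and note that $D\subseteq B$.

Fix $\alpha=\alpha_i$. For $x\in S$, let $Z_1\subseteq D_1$ and $Z_2\subseteq D_2$ be the components through $x$, with local equations $t_1$ and $t_2$. By (K2) and Lemma \ref{brauer} (1), there is an integer $c_x\geq1$ with
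\begin{equation}\label{cx}
c_x\,\chi(\Frob_x)=\inv_x\partial_{Z_1}\alpha=-\inv_x\partial_{Z_2}\alpha .
\end{equation}
Put $u_x=t_1^{c_x}+t_2^{c_x}$. Its restrictions to $Z_1$ and $Z_2$ vanish to order $c_x$ at $x$. Let $T$ consist of $B\cap H$, the nonregular points of $B$ (which include $S$), and the closed points of the nonglobal components. Put $u_y=1$ for $y\in T\setminus S$. For a global component $\Gamma$ of $B$, let $L_\Gamma$ be the extension defined by $\chi|_\Gamma$.

If $\Gamma\not\subseteq D$, then $\Gamma$ avoids $S$ and \eqref{reciprocity} is trivial. If $\Gamma\subseteq D$, then \eqref{reciprocity} states that $\sum_{x\in S\cap\Gamma}c_x\chi(\Frob_x)=0$. By \eqref{cx}, this is the reciprocity law for $\partial_\Gamma\alpha$. So Lemma \ref{function} gives a function $f$. We choose $N$ larger than all the $c_x$, and so large that on each component $\Gamma$ of $B$ the function $f/u_{y(w)}$ is a local norm for $\chi|_\Gamma$ at every place $w$ over $T$.

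Put $\beta=\chi\cup\{a,f\}$. By (K3), it is enough to show that $\partial_Z\beta=\partial_Z\alpha$ for every prime divisor $Z$.

If $Z\subseteq H$, both residues are zero, by Lemma \ref{brauer} (3) and because $Z\not\subseteq D$.

If $Z\subseteq B$, then $\partial_Z\beta=\ord_Z(a)\,\chi|_Z\cup(f|_Z)$. Its invariants outside $T$ vanish, since there $\chi|_Z$ is unramified, and either $f$ is a unit or the place splits. Its invariants over $T\setminus S$ vanish by the choice of $N$. At $x\in S$ its invariant is $\ord_Z(a)\,c_x\chi(\Frob_x)$, where $\ord_Z(a)$ is $1$ on $D_1$ and $-1$ on $D_2$. By \eqref{cx}, $\partial_Z\beta$ and $\partial_Z\alpha$ have the same local invariants, so they are equal.

Finally let $Z\not\subseteq B\cup H$. Then $\partial_Z\alpha=0$ and $\partial_Z\beta=-\ord_Z(f)\,\chi|_Z\cup(a|_Z)$. We may assume that $\ord_Zf\neq0$. We show that $\chi|_Z\cup(a|_Z)$ has trivial invariant at every place $w$ of $K_Z$. Let $y=y(w)$. As $f$ is not a unit at $y$, we have $y\notin T\setminus S$. The following cases remain.
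\begin{itemize}
\item If $y\notin B\cup H$, then $\chi|_Z$ is unramified at $w$ and $a$ is a unit.
\item If $y\in H\setminus B$, then Lemma \ref{brauer} (4) applies.
\item If $y\in B\setminus T$, then $\chi$ is unramified at $y$, and $\chi(\Frob_y)=0$ by Lemma \ref{function} (2). So $\chi|_Z$ is trivial at $w$.
\item If $y\in S$, then $f$ is regular at $y$ and vanishes on $Z$. With $c=c_y$ we have $f\equiv t_1^c+t_2^c\bmod\fm_y^{c+1}$, and so $w(t_1^c+t_2^c)>c\min(w(t_1),w(t_2))$. This forces $w(t_1)=w(t_2)$. Hence $w(a)=0$, and $\chi|_Z$ is unramified at $w$.
\end{itemize}
Therefore $\partial_Z\beta=0$, and $\alpha=\beta$.
\end{proof}

\begin{cor}
Let $F$ be the function field of a curve over a totally imaginary number field or over any $p$-adic field. Then every finite set of $3$-fold Pfister forms over $F$ is linked. Equivalently, any finitely many octonion algebras over $F$ contain a common quaternion algebra.
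\end{cor}

\begin{proof}
Take $\ell=2$ in Theorem \ref{curves}, and argue as in Corollary \ref{pfister}.
\end{proof}

Our results do not cover varieties of dimension at least two over number fields, or over $p$-adic fields when $p$ divides $n$.

\begin{ques}
Let $F$ be finitely generated of transcendence degree $d-1\geq2$ over a totally imaginary number field or a $p$-adic field. Is $K^M_{d+1}(F)/n$ strongly linked for every $n$?
\end{ques}

Lemma \ref{function} is available over these base rings for every $n$. A proof along the lines of Proposition \ref{tame} would need substitutes for Lemma \ref{units} and Proposition \ref{hasse} at the points whose residue characteristic divides $n$.

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{CTHS05}

\bibitem[Bec18]{Becher} K. J. Becher, \emph{Triple linkage}, Ann. K-Theory \textbf{3} (2018), 369--378.

\bibitem[BG22]{BG} K. J. Becher and P. Gupta, \emph{Strong linkage for function fields of surfaces}, Manuscripta Math. \textbf{168} (2022); arXiv:2001.02924.

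\bibitem[BK86]{BK} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES \textbf{63} (1986), 107--152.

\bibitem[CDL18]{CDL} A. Chapman, A. Dolphin and D. B. Leep, \emph{Triple linkage of quadratic Pfister forms}, Manuscripta Math. \textbf{157} (2018); arXiv:1706.04929.

\bibitem[CT19]{CT} A. Chapman and J.-P. Tignol, \emph{Linkage of Pfister forms over $\mathbb{C}(x_1,\dots,x_n)$}, Ann. K-Theory \textbf{4} (2019), 521--524.

\bibitem[CTHS05]{CTHS} J.-L. Colliot-Th\'el\`ene, D. Harari and A. N. Skorobogatov, \emph{Compactification \'equivariante d'un tore (d'apr\`es Brylinski et K\"unnemann)}, Expo. Math. \textbf{23} (2005), 161--170.

\bibitem[Daa24]{Daans} N. Daans, \emph{Linkage of Pfister forms over semi-global fields}, Math. Z. (2024); arXiv:2402.10826.

\bibitem[EKM08]{EKM} R. Elman, N. Karpenko and A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, AMS Colloquium Publications 56, 2008.

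\bibitem[Gos21]{Gosavi} S. Gosavi, \emph{Galois cohomology of function fields of curves over non-archimedean local fields}, arXiv:2105.08172.

\bibitem[Hac08]{Hacking} P. Hacking, \emph{The homology of tropical varieties}, Collect. Math. \textbf{59} (2008), 263--273.

\bibitem[IT14]{IT} L. Illusie and M. Temkin, \emph{Expos\'e X. Gabber's modification theorem (log smooth case)}, Ast\'erisque \textbf{363--364} (2014), 167--212.

\bibitem[Kat86]{Kato} K. Kato, \emph{A Hasse principle for two dimensional global fields}, J. Reine Angew. Math. \textbf{366} (1986), 142--183.

\bibitem[KS12]{KS} M. Kerz and S. Saito, \emph{Cohomological Hasse principle and motivic cohomology for arithmetic schemes}, Publ. Math. IH\'ES \textbf{115} (2012), 123--183.

\bibitem[Lee13]{Leep} D. B. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. Reine Angew. Math. \textbf{679} (2013), 65--73.

\bibitem[Len76]{Lenstra} H. W. Lenstra, \emph{$K_2$ of a global field consists of symbols}, in: Algebraic $K$-theory, Lecture Notes in Math. 551, Springer, 1976, 69--73.

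\bibitem[Lip78]{Lipman} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. \textbf{107} (1978), 151--207.

\bibitem[PS10]{PS10} R. Parimala and V. Suresh, \emph{The $u$-invariant of the function fields of $p$-adic curves}, Ann. of Math. \textbf{172} (2010), 1391--1405.

\bibitem[PS16]{PS16} R. Parimala and V. Suresh, \emph{Degree three cohomology of function fields of surfaces}, Int. Math. Res. Not. (2016); arXiv:1012.5367.

\bibitem[Ser97]{Serre} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Sur20]{Suresh} V. Suresh, \emph{Third Galois cohomology group of function fields of curves over number fields}, Algebra Number Theory \textbf{14} (2020); arXiv:1706.03089.

\bibitem[Tev07]{Tevelev} J. Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. \textbf{129} (2007), 1087--1104.

\bibitem[Voe11]{Voe} V. Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. \textbf{174} (2011), 401--438.

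\end{thebibliography}

\end{document}
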